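\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Limit points of spectral numbers]{Limit points of spectral numbers of hypersurface singularities}
\author{Claude}
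\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n,k\geq 1$ and consider the $k$-th spectral numbers of all isolated hypersurface singularities in $n$ variables. We show that the limit points of this set are exactly $0$ and the minimal exponents of singular hypersurfaces in $n-1$ variables, and that each is approached only from above. In particular they are rational and do not depend on $k$. This extends Koll\'ar's theorem on limits of log canonical thresholds to the whole spectrum.
\end{abstract}
\maketitle

\section{Introduction}

We write $R=\C[x_1,\ldots,x_n]$ and $\m=(x_1,\ldots,x_n)$. For $f\in R$, let $J_f$ be the ideal of partial derivatives of $f$. If $f\in\m^2$ has an isolated singularity at the origin, with Milnor number $\mu$, its Steenbrink spectrum is a list of rational numbers
\[
0<\alpha_1(f)\leq\alpha_2(f)\leq\cdots\leq\alpha_\mu(f)<n .
\]
The first of these is the \emph{minimal exponent} $\ta_0(f)$. The minimal exponent $\ta_x(f)$ is defined at every point $x$ of every hypersurface in a smooth variety. It is finite exactly at the singular points, and $\min\{\ta_x(f),1\}$ is the log canonical threshold; see \cite[\S6]{MP}.

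Let $S_{n,k}$ be the set of all values $\alpha_k(f)$, for $f$ in $n$ variables with $\mu\geq k$. Let $T_n$ be the set of minimal exponents at singular points, isolated or not, of hypersurfaces in smooth $n$-dimensional varieties. Thus $T_0=\emptyset$.

\begin{s}\label{prob}
\textbf{Problem:} Determine the limit points of $T_n$ and of $S_{n,k}$.
\end{s}

This is the form taken, for the spectrum, by Koll\'ar's accumulation conjecture for log canonical thresholds \cite[\S8]{Ko1}. That conjecture was proved for ideals by de Fernex and Musta\c{t}\u{a} \cite{dFM} and for hypersurfaces by Koll\'ar \cite{Ko2}: the limit points in dimension $n$ are $0$ and the thresholds below $1$ in dimension $n-1$. Limits from below were excluded in \cite{dFEM}, and both results were extended to singular pairs in \cite{HMX}. These theorems answer \ref{prob} for $k=1$ and limits smaller than $1$. For the rest of the spectrum, Saito's proof of Steenbrink's conjecture \cite{Sa3} describes the special sequences $g+\ell^N$, with $\ell$ linear. Musta\c{t}\u{a} and Popa asked whether $T_n$ satisfies the ascending chain condition \cite[\S6]{MP}. That property comes out along the way below, but it does not locate the limit points, which are our subject.

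\begin{example}\label{ex}
Let $g$ have an isolated singularity in $n-1$ variables and let $N>k$. The Thom--Sebastiani theorem \cite{SS} gives
\[
\alpha_1(g)+\frac1N\leq\alpha_k(g+x_n^N)\leq\alpha_1(g)+\frac kN .
\]
So $\alpha_1(g)$ is a limit point of every $S_{n,k}$. If $\alpha_1(g)\geq1$, all these singularities have log canonical threshold $1$, and the results on thresholds cannot tell them apart.
\end{example}

We prove that, in the limit, no other values occur.

\begin{theorem}\label{main-T}
Let $n,k\geq1$. The set of limit points of $S_{n,k}$ is $T_{n-1}\cup\{0\}$. None of them is a limit from below.
\end{theorem}

The strategy resembles that of Puthenpurakal's finiteness theorem for associated primes of local cohomology \cite{P}. There one first passes to a relative problem for two ideals. Given infinitely many counterexamples, a maximal choice then produces an ideal which is the intersection of any infinite subfamily of them. Finally, excellence and holonomic modules over a power series ring give a contradiction. Our proof has three analogous steps. For sequences of power series, the second step is the generic limit of \cite{dFM,Ko2}.

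Our relative problem concerns the local cohomology module
\[
B_f=H^1_{(t-f)}(R[t])=\bigoplus_{i\geq0}R\,\partial_t^i\delta
\]
and the two ideals $(t)\subseteq(\m,t)$. The order of an element along $(t)$, written $\ord_t$, governs the spectrum but is not determined by a jet of fixed order. The order along $(\m,t)$, where $x_i$ has weight $1$ and $t$ has weight $e$, is written $\ord_e$. It is determined by the $e$-jet of $f$. Both orders are defined in \ref{weights}.

A \emph{$k$-functional} for $f$ is a non-zero linear map $\lambda\colon R\to\C$ vanishing on $J_f+\m^k$. For $u=\sum_{i=0}^ng_i\partial_t^i\delta$ put $\lambda(u)=\lambda(g_n)$. Taking suprema over all such $u$ with $\lambda(u)\neq0$, set
\[
\beta(f,\lambda)=\sup\ord_t u,\qquad h_e(f,\lambda)=\sup\ord_e u,\qquad d_e(f,\lambda)=h_e(f,\lambda)-e\beta(f,\lambda).
\]
The next result compares the two orders, and Theorem \ref{main-T} rests on it.

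\begin{theorem}\label{main}
Let $0\neq f\in\m^2$, let $\lambda$ be a $k$-functional for $f$, and let $e$ run over the positive integers. The suprema above are finite and attained. Moreover:
\begin{enumerate}[\rm (a)]
\item $h_e(f,\lambda)$ depends only on $\lambda$ and on $f$ modulo $\m^{e+1}$.
\item The sequence $d_e(f,\lambda)$ is convex and non-increasing.
\item $0\leq d_e(f,\lambda)\leq n+k$.
\item Suppose $\beta(f,\lambda)\leq0$ and the origin is isolated in
\[
\{x\in V(f)\mid\ta_x(f)\leq n+\beta(f,\lambda)\}.
\]
Then $d_e(f,\lambda)=0$ for all large $e$.
\end{enumerate}
\end{theorem}

Part (b) is modelled on the summation formula for multiplier ideals \cite{Ta} and on the convexity argument of Berndtsson and Lempert \cite{BL}. Weighted and multivariate $V$-filtrations on Hodge modules are studied in \cite{CDO,DY}; the little that we need of them is proved here. Parts (c) and (d) are what locate the limit points.

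Theorem \ref{main-T} has the following consequences.

\begin{corollary}\label{cor-T}
The set $T_n\cup\{0\}$ is closed. For $n\geq1$ the set of limit points of $T_n$ is $T_{n-1}\cup\{0\}$, and none is a limit from below.
\end{corollary}

\begin{corollary}\label{cor-fin}
If a compact interval in $(0,\infty)$ misses $T_{n-1}$, then its intersection with $S_{n,k}$ is a finite set for every $k$.
\end{corollary}

\begin{corollary}\label{cor-gap}
Given $n,k$ and $c>0$ there is $\varepsilon>0$ with the following property. An isolated singularity in $n$ variables with at most $k$ spectral numbers below $c$ has none in $(c-\varepsilon,c)$. For $c=1$ this applies to all singularities of geometric genus at most $k$.
\end{corollary}

Section two fixes notation and collects facts on weighted orders. Section three proves a subadditivity property by blowing up a plane, and section four constructs the limit of a sequence of singularities. Theorems \ref{main} and \ref{main-T} are proved in sections five and six. The latter proof uses two bounds on denominators, which are postponed to section seven. Section eight deduces the corollaries.

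\section{Generalities}

All $D$-modules are left modules. On affine varieties we identify sheaves with their global sections.

\begin{s}\label{weights}
Let $D$ be the Weyl algebra in $x_1,\ldots,x_N$. A \emph{weight} is a non-zero $v\in\Z_{\geq0}^N$. Put $|v|=\sum v_i$ and $\theta_v=\sum v_i\partial_ix_i$. Let $V^l_vD$ be the span of the monomials $x^a\partial^b$ with $v\cdot(a-b)\geq l$.

For an element $u$ of a $D$-module, its \emph{$b$-function for $v$} is the monic polynomial $b$ of least degree with $b(\theta_v)u\in V^1_vD\cdot u$. It exists if the module is holonomic \cite[Theorem 5.1.2]{SST}. When its roots are rational, $\ord_vu$ denotes the least root, with $\ord_vu=\infty$ if $b=1$. The definition gives $\ord_{mv}=m\ord_v$ for positive integers $m$. We write $V^\gamma_v=\{u\mid\ord_vu\geq\gamma\}$.

For the variables $x_1,\ldots,x_n,t$ put $\theta=\sum_{i=1}^n\partial_ix_i$ and $\tau=\partial_tt$. The subscripts $t$ and $e$ stand for the weights $(0,\ldots,0,1)$ and $(1,\ldots,1,e)$. The subscript $x$ stands for the weight $(1,\ldots,1)$ on $\A^n$.
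\end{s}

\begin{s}\label{hodge}
We use the following facts about the filtered $D$-module $(M,F)$ underlying a mixed Hodge module. The filtration $F$ may be shifted freely.
\begin{enumerate}[\rm (H1)]
\item Along a smooth divisor $z=0$ there is a discrete good filtration $V^\gamma M$, $\gamma\in\Q$, with $\partial_zz-\gamma$ nilpotent on $\gr^\gamma_V$. It consists of the sections whose $b$-function has all roots $\geq\gamma$, and $zV^\gamma=V^{\gamma+1}$ for $\gamma>0$. Each $\gr_V^\gamma$, with the induced filtration $F$, is a direct summand of a mixed Hodge module on the divisor. See \cite[\S3]{Sa1}, \cite[\S2]{Sa2} and \cite[\S2]{CDMO}.
\item If $M$ is the direct image under the inclusion $j$ of $\{z\neq0\}$, then $F_pM=\sum_{i\geq0}\partial_z^i(V^0M\cap j_*j^*F_{p-i}M)$. See \cite[3.2.3]{Sa1} and \cite[2.8]{Sa2}.
\item On a smooth projective variety, $\mathbb{H}^i(\gr^F_p\mathrm{DR}(M)\otimes L)=0$ for $i>0$ and $L$ ample. Here the de Rham complex ends in degree $0$. See \cite[2.33]{Sa2}.
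\item On $\A^n$, the map $(\partial_1,\ldots,\partial_n)\colon(F_{p-1}\gr_x^{\gamma+1}M)^n\to F_p\gr_x^\gamma M$ is onto for $\gamma<0$ \cite[Theorem 1.1]{CD}. Hence
\[
F_pM=(F_pM\cap V^0_xM)+\sum_i\partial_iF_{p-1}M .
\]
The same holds for direct summands of $M$.
\end{enumerate}
\end{s}

\begin{s}\label{deform}
Let $M$ be a mixed Hodge module on $\A^N$ with $F_{-1}M=0$, and let $v$ be a weight. Pull $M$ back by the smooth map $\A^N\times\mathbb{G}_m\to\A^N$ given by $x_i=z^{v_i}y_i$. Let $M_v$ be the direct image on $\A^N\times\A^1$. Then $M_v=M[z^{\pm1}]$, with $y_i=z^{-v_i}x_i$ and $\partial_{y_i}=z^{v_i}\partial_{x_i}$. The operator $\partial_zz$ acts on $Mz^a$ as $\theta_v-|v|+a+1$.

The operators of positive weight along $z=0$ carry $uz^a$ to a graded subspace whose component in degree $a$ is $(V^1_vD\cdot u)z^a$. Therefore
\begin{equation}\label{order}
uz^a\in V^\gamma M_v\iff\ord_vu+a+1-|v|\geq\gamma .
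\end{equation}
Also $V^\gamma M_v$ is graded by the powers of $z$, being stable under $z\partial_z-\sum v_iy_i\partial_{y_i}$.

By (H1), orders are thus rational or infinite, and the $V_v^\gamma$ form a discrete filtration of $M$ by subspaces. We have $V^l_vD\cdot V_v^\gamma\subseteq V_v^{\gamma+l}$, and $\theta_v-\gamma$ is nilpotent on $\gr^\gamma_vM$. By (H2),
\begin{equation}\label{sandwich}
(F_pM)[z^{\pm1}]\cap V^0M_v\ \subseteq\ F_pM_v\ \subseteq\ V^{-p}M_v .
\end{equation}
\end{s}

\begin{lemma}[with hypotheses as in \ref{deform}]\label{eigen}
Suppose $M=Du$ and $b(\theta_w)u\in V^1_vD\cdot u$ for a weight $w$ and a non-zero polynomial $b$. Then every eigenvalue of $\theta_w$ on $\gr_v^\gamma M$ is congruent modulo $\Z$ to a root of $b$. In particular, for $w=v$, so is every finite value of $\ord_v$.
\end{lemma}
\begin{proof}
Put $U^i=V^i_vD\cdot u$. If $P$ is a monomial in $V_v^iD$ of $w$-weight $l$, then $b(\theta_w-l)Pu=Pb(\theta_w)u\in U^{i+1}$. So, for any $i'$, each element of $M$ is carried into $U^{i'}$ by a product of integer translates of $b(\theta_w)$. For large $i'$ we have $U^{i'}\subseteq V_v^{>\gamma}$.
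\end{proof}

\begin{s}\label{Bf}
In $B_f$ we have $t\delta=f\delta$ and $\partial_i\delta=-(\partial_if)\partial_t\delta$. It is a simple holonomic module. It underlies a Hodge module on $\A^{n+1}$, with $F_pB_f=\bigoplus_{i\leq p}R\,\partial_t^i\delta$.

Let $f\neq0$. For $\gamma\leq n+1$, let $I^\gamma(f)\subseteq R$ be the ideal of coefficients of $\partial_t^n\delta$ in the elements of $F_nB_f\cap V_t^{\gamma-n}$. This is Saito's microlocal multiplier ideal \cite{Sa4}. We need the following facts.
\begin{enumerate}[\rm (S1)]
\item The zero set of $I^\gamma(f)$ and the support of $F_nB_f/(F_nB_f\cap V_t^{\gamma-n})$ both equal $\{x\in V(f)\mid\ta_x(f)<\gamma\}$. Also $\delta\in V_t^{>0}$. See \cite[\S2]{CDMO} and \cite[\S6]{MP}.
\item If the origin is an isolated singularity, the length of $(R/(I^\gamma(f)+J_f))_\m$ is the number of spectral numbers smaller than $\gamma$ \cite[Proposition 1.4]{JKSY}.
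\item If $H$ is the hyperplane $x_i=a$ with $a$ general, then $\ta_x(f|_H)=\ta_x(f)$ for all $x\in V(f)\cap H$ \cite[Theorem 1.2]{CDMO}.
\item If two singular germs on a smooth $n$-fold agree modulo the $d$-th power of the maximal ideal, with $d\geq2$, their minimal exponents differ by at most $n/d$ \cite[\S6]{MP}.
\end{enumerate}
\end{s}

\begin{lemma}\label{jets}
Let $f,g\in R$ with $g-f\in\m^{e+1}$. The $R[\partial_t]$-linear bijection $\iota\colon B_f\to B_g$ with $\iota(\delta)=\delta$ preserves $b$-functions for the weight $(1,\ldots,1,e)$.
\end{lemma}
\begin{proof}
Put $r=g-f$. Let $\sigma$ be the automorphism of $D$ fixing $x_i$ and $\partial_t$, with $\sigma(t)=t-r$ and $\sigma(\partial_i)=\partial_i+(\partial_ir)\partial_t$. Then $\iota(Pu)=\sigma(P)\iota(u)$. Both $\sigma-1$ and $\sigma^{-1}-1$ map $V^l_eD$ into $V^{l+1}_eD$, and the assertion follows.
\end{proof}

The next lemma is also needed for power series. Let $K$ be an algebraically closed field of characteristic zero. Let $\Dc_x$ be $K[x]\langle\partial_1,\ldots,\partial_n\rangle$ or $K[[x]]\langle\partial_1,\ldots,\partial_n\rangle$, and put $\Dc=\Dc_x[t]\langle\partial_t\rangle$. The filtrations $V_x$, $V_t$, $V_e$ extend in the evident way.

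\begin{lemma}\label{two}
Let $u$ be an element of a $\Dc$-module and put $G=V^0_t\Dc u/V^1_t\Dc u$. Suppose a non-zero polynomial $b(\tau)$ kills $G$. Let $u_\eta$ be the components of the class of $u$ in the generalized eigenspaces $G_\eta$ of $\tau$. Suppose $b_\eta(\theta)u_\eta\in V^1_x\Dc_xu_\eta$ for non-zero polynomials $b_\eta$. Then for all large $e$ there is a non-zero polynomial $\tilde b$ with
\[
\tilde b(\theta+e\tau)u\in V^1_e\Dc u,
\]
all of whose roots have the form $e\eta+\gamma$ with $b(\eta)=b_\eta(\gamma)=0$.
\end{lemma}
\begin{proof}
Choose polynomials $\pi_\eta$ with sum $1$ which give the idempotents of $K[\tau]/(b)$. The hypotheses are finitely many equations
\[
b(\tau)u=Qu,\qquad b_\eta(\theta)\pi_\eta(\tau)u=Q'_\eta\pi_\eta(\tau)u+Q_\eta u,
\]
with $Q,Q_\eta\in V^1_t\Dc$ and $Q'_\eta\in V^1_x\Dc_x$. Once $e$ exceeds the orders of $Q$ and the $Q_\eta$, all right-hand sides lie in $V^1_e\Dc u$. So in $V^0_e\Dc u/V^1_e\Dc u$ the class of $\pi_\eta(\tau)u$ is killed by $b_\eta(\theta)$ and by a power of $\tau-\eta$. As $\theta$ and $\tau$ commute, we are done.
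\end{proof}

\begin{lemma}\label{lower}
Let $u\in V_t^\beta B_f$. There is a constant $C$ with $\ord_eu\geq e\beta-C$ for all large $e$. If the class of $u$ lies in $V^0_x\gr^\beta_tB_f$, one may take $C=0$.
\end{lemma}
\begin{proof}
We may assume $u\neq0$, so $u$ generates $B_f$. Any two good $V$-filtrations are comparable, so $V_t^{\beta+l}\subseteq V^1_tD\cdot u$ for some $l$. Thus the module $G$ of Lemma \ref{two} is a subquotient of $V_t^\beta/V_t^{\beta+l}$. It is holonomic over $\Dc_x$, and its eigenvalues $\eta$ are $\geq\beta$. Lemma \ref{two} now gives the first assertion.

On the kernel of $G\to\gr_t^\beta B_f$ the eigenvalues of $\tau$ exceed $\beta$. So $G_\beta$ embeds in $\gr_t^\beta B_f$, and $u_\beta$ maps to the class of $u$. Under the second hypothesis we can therefore take $b_\beta$ with roots $\geq0$. The numbers $e\eta+\gamma$ with $\eta>\beta$ have real part greater than $e\beta$ for large $e$.
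\end{proof}

\section{The blow-up of the plane}

\begin{s}\label{setup}
\emph{Setup:} Let $M$ be a mixed Hodge module on $\A^N$ with $F_{-1}M=0$. Let $v',v''$ be weights and put $v=v'+v''$. Let $\Sigma$ be the blow-up of $\Spec\C[z_1,z_2]$ at the origin. Put $X=\A^N\times\Sigma$, with exceptional divisor $E$.

Pull $M$ back to $\A^N\times\mathbb{G}_m^2$ by $x_i=z_1^{v_i'}z_2^{v_i''}y_i$, and let $\Mc$ be the direct image on $X$. Its sections lie in $M[z_1^{\pm1},z_2^{\pm1}]$. Those of $F_p\Mc$ have coefficients in $F_pM$, so $F_{-1}\Mc=0$. The variety $X$ is the union of the affine open sets
\[
U_1=\A^N\times\Spec\C[z_1,z_2/z_1],\qquad U_2=\A^N\times\Spec\C[z_2,z_1/z_2].
\]
In particular $H^2$ vanishes for quasi-coherent sheaves on $X$, and $H^1$ is right exact.
\end{s}

\begin{lemma}[with hypotheses as in \ref{setup}]\label{vanish}
For $p\geq0$ we have $H^1(X,F_p\Mc(-pE))=0$.
\end{lemma}
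\begin{proof}
It suffices to show that $H^1(X,\gr^F_i\Mc(-lE))=0$ for $l\geq i\geq0$. Let $\Theta$ be the tangent sheaf of $X$. Since $\omega_X=\Oc(E)$, a graded piece of the de Rham complex of $\Mc$ is $C^\bullet(E)$, where
\[
C^\bullet=[\cdots\to\Theta\otimes\gr^F_{i-1}\Mc\to\gr^F_i\Mc]
\]
ends in degree $0$.

Compactify $X\to\A^N\times\A^2$ to $\pi\colon\PP^N\times\mathrm{Bl}_0\PP^2\to\PP^N\times\PP^2$, and extend $\Mc$ by direct image. The bundle $\Oc(-(l+1)E)$ is $\pi$-ample. Apply (H3) to its twists by high powers of an ample bundle on the base. By the Leray spectral sequence and Serre's theorems, the first higher direct image of the twisted de Rham piece vanishes. Hence $\mathbb{H}^1(X,C^\bullet(-lE))=0$. As $H^2$ vanishes on $X$, this says that
\[
H^1(X,\Theta\otimes\gr^F_{i-1}\Mc(-lE))\to H^1(X,\gr^F_i\Mc(-lE))
\]
is onto. This settles the case $i=0$.

The sheaf $\Theta(-E)$ is globally generated. Indeed, on $U_1$ it is generated by the global sections $z_1\partial_{y_j}$, $z_1\partial_{z_1}+z_2\partial_{z_2}$ and $z_1^2\partial_{z_2}$, and $U_2$ is symmetric. So the group on the left is a quotient of a sum of copies of $H^1(X,\gr^F_{i-1}\Mc(-(l-1)E))$. This vanishes by induction on $i$.
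\end{proof}

\begin{proposition}[with hypotheses as in \ref{setup}]\label{sum}
For $p\geq0$ and integers $\gamma',\gamma''$,
\[
F_pM\cap V_v^{\gamma'+\gamma''+3p+1}\subseteq(F_pM\cap V_{v'}^{\gamma'})+(F_pM\cap V_{v''}^{\gamma''}).
\]
\end{proposition}
\begin{proof}
Each of the open sets
\[
\{z_2\neq0\}\subseteq U_2,\qquad\{z_1\neq0\}\subseteq U_1,\qquad U_1\cap U_2
\]
is $\A^N\times\A^1\times\mathbb{G}_m$. The coordinates $(z,w)$ on the last two factors are $(z_1,z_2)$, $(z_2,z_1)$ and $(z_1,z_2/z_1)$ respectively. After the $y_i$ are rescaled by powers of $w$, the restriction of $\Mc$ is the pull-back of $M_{v'}$, $M_{v''}$ and $M_v$ respectively. So \eqref{order} and \eqref{sandwich} apply on each of them.

Let $u$ lie in the left-hand side. Put $a_1=|v'|-1-p-\gamma'$ and $a_2=|v''|-1-p-\gamma''$. Then
\[
\ord_vu+(a_1+a_2-p)+1-|v|\geq0 .
\]
Hence $uz_1^{a_1}z_2^{a_2}$ is a section of $F_p\Mc(-pE)$ on $U_1\cap U_2$. By Lemma \ref{vanish} it equals $s'+s''$, where $s'$ and $s''$ are sections of $F_p\Mc$ on $U_2$ and $U_1$.

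Let $u',u''\in F_pM$ be the coefficients of $z_1^{a_1}z_2^{a_2}$ in $s'$ and $s''$. Then $u=u'+u''$. On $\{z_2\neq0\}$ we have $s'\in V^{-p}$, and this subspace is graded. So $\ord_{v'}u'\geq|v'|-1-a_1-p=\gamma'$. In the same way $\ord_{v''}u''\geq\gamma''$.
\end{proof}

\begin{corollary}\label{subadd}
Let $\lambda$ be a non-zero linear form on $F_pM$. For a weight $w$ put $h(w)=\sup\{\ord_wu\mid u\in F_pM,\ \lambda(u)\neq0\}$. Then $h(v'+v'')\leq h(v')+h(v'')$.
\end{corollary}
\begin{proof}
We may assume the right-hand side is finite. Take $\gamma'=\lfloor h(v')\rfloor+1$ and $\gamma''=\lfloor h(v'')\rfloor+1$ in Proposition \ref{sum}. Then $\lambda$ kills both summands, so
\[
h(v'+v'')\leq h(v')+h(v'')+3p+3 .
\]
Apply this to $mv'$ and $mv''$, divide by $m$, and let $m\to\infty$.
\end{proof}

\section{Countably many singularities}

\begin{s}\label{const}
\textbf{Construction:} Let $f_1,f_2,\ldots$ be a sequence in $\m^2$. Let $A_d$ be the polynomial ring over $\C$ whose variables are the coefficients of a polynomial of degree less than $d$. The truncation of $f_j$ defines a maximal ideal $\mathfrak{n}_j$ of $A_d$.

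Among the ideals of $A_d$ contained in $\mathfrak{n}_j$ for infinitely many $j$, choose a maximal one $P_d$. Discard the indices with $P_d\nsubseteq\mathfrak{n}_j$. By maximality, an element outside $P_d$ lies in only finitely many of the remaining $\mathfrak{n}_j$. So $P_d$ is prime, and it is the intersection of any infinite subfamily of them; compare \cite[\S5, Claim 2]{P}.

Do this successively for $d=1,2,\ldots$ and pass to a diagonal subsequence. Then $P_{d+1}\cap A_d=P_d$. Let $K$ be an algebraic closure of the fraction field of $\bigcup_dA_d/P_d$. The images of the variables are the coefficients of a series $\Phi\in\m^2K[[x]]$, which we call the \emph{limit} of the subsequence.
\end{s}

The field $K$ is algebraically closed of the same cardinality as $\C$. It is therefore abstractly isomorphic to $\C$, and the results of section two hold for polynomials over $K$.

\begin{proposition}[with hypotheses as in \ref{const}]\label{special}
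Let $A\subseteq K$ be a finitely generated $\C$-algebra containing $A_d/P_d$. For all large $j$ there is a $\C$-algebra map $A\to\C$ which carries $\Phi$ to $f_j$ modulo $\m^d$.
\end{proposition}
\begin{proof}
The image of the dominant map $\Spec A\to\Spec A_d/P_d$ contains a non-empty open set. By construction this open set contains $\mathfrak{n}_j$ for all large $j$. Take a closed point of the fibre.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
We drop $(f,\lambda)$ from the notation. Part (a) is Lemma \ref{jets}.

Since $\delta\in V^{>0}_t$, we have $\beta\geq-n$. Multiplication by $t$ preserves the degree in $\partial_t$ and multiplies the leading coefficient by $f$. As $V_t^{1+k}=t^kV^1_t$, the form $\lambda$ kills $F_nB_f\cap V_t^{1+k}$. So $\beta$ is finite.

Next suppose $f\in\m^{e+1}$. By Lemma \ref{jets} we may compute $h_e$ in $B_0$. There $x^a\partial_t^i\delta$ is an eigenvector of $\theta+e\tau$ with eigenvalue $n+|a|-ei$. The order of an element is the least eigenvalue occurring in it. If $\lambda(u)\neq0$, some $x^a\partial_t^n\delta$ with $|a|<k$ occurs in $u$. Thus
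\begin{equation}\label{mult}
h_e\leq n+k-1-en\qquad\text{if }f\in\m^{e+1}.
\end{equation}
This always applies for $e=1$, and gives $d_1\leq n+k$.

(b) Corollary \ref{subadd} gives $h_{e+1}\leq h_e+\beta$, and $2h_e\leq h_{e-1}+h_{e+1}$ for $e\geq2$. In particular every $h_e$ is finite. The suprema are attained because the filtrations are discrete.

(c) The upper bound follows from (b) and the bound on $d_1$. Choose $u\in F_nB_f\cap V^\beta_t$ with $\lambda(u)\neq0$, and apply (H4) to $\gr^\beta_tB_f$. We find $w_i\in F_{n-1}B_f\cap V_t^\beta$ such that the class of $u'=u-\sum\partial_iw_i$ lies in $V^0_x\gr_t^\beta B_f$. The coefficient of $\partial_t^n\delta$ in $\partial_iw_i$ is a multiple of $\partial_if$. So $\lambda(u')=\lambda(u)\neq0$. By Lemma \ref{lower}, $h_e\geq\ord_eu'\geq e\beta$ for large $e$. By (b), $d_e\geq0$ for all $e$.

(d) Choose $\varepsilon\in(0,1)$ with $V_t^{>\beta}=V_t^{\beta+\varepsilon}$. By (S1) there are $L\geq1$ and $q\in R\setminus\m$ with
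\[
q\,\m^LF_nB_f\subseteq V_t^{\beta+\varepsilon}.
\]
The left-hand side is a finitely generated $R$-module. Apply Lemma \ref{lower} to its generators, and note that multiplication by $q$ does not change $\ord_e$. We obtain a constant $C$ such that, for all large $e$, every element of $\m^LF_nB_f$ has $\ord_e\geq e(\beta+\varepsilon)-C$.

Let $e$ be so large that also $e\varepsilon>C+n+k+L$. Choose $u\in F_nB_f$ with $\ord_eu=h_e$, and let $\bar u\neq0$ be its class in $\gr^{h_e}_eB_f$. For $|a|=L$ we have $\ord_e(x^au)>h_e+L$ by (c), so $x^a\bar u=0$. The identity
\[
\sum_{|a|=L}\frac{L!}{a!}\,\partial^ax^a=\theta(\theta+1)\cdots(\theta+L-1)
\]
shows that its right-hand side kills $\bar u$. So does a power of $\theta+e\tau-h_e$. Hence $\theta$ and $\tau$ have a common eigenvector in $\gr^{h_e}_eB_f$, with eigenvalues $\gamma$ and $\eta$ satisfying
\[
-L<\gamma\leq0,\qquad\gamma+e\eta=h_e=e\beta+d_e .
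\]

Let $b$ be the $b$-function of $\delta$ along $t=0$, and let $r$ be a common denominator of its roots. For large $e$ we have $b(\tau)\delta\in V^1_eD\cdot\delta$. By Lemma \ref{eigen} both $\beta$ and $\eta$ lie in $\frac1r\Z$. Now $e(\eta-\beta)=d_e-\gamma$ lies between $0$ and $n+k+L$. For $e>r(n+k+L)$ this forces $\eta=\beta$, and so $d_e=\gamma\leq0$. By (c), $d_e=0$.
\end{proof}

\section{Proof of Theorem \ref{main-T}}

We need Propositions \ref{den1} and \ref{den2}, whose proofs are independent of the present section. We also use an elementary remark:
\begin{equation}\label{colength}
\text{if an ideal $\mathfrak{a}$ of $R_\m$ satisfies }\ell\big(R_\m/(\mathfrak{a}+\m^k)\big)<k,\text{ then }\m^{k-1}\subseteq\mathfrak{a}.
\end{equation}
Indeed $\mathfrak{a}+\m^i=\mathfrak{a}+\m^{i+1}$ for some $i<k$, and Nakayama's lemma applies.

\begin{proof}[Proof of Theorem \ref{main-T}]
We first show that the listed points are limit points. The singularities $\sum x_i^N$ give the limit point $0$. Let $c\in T_{n-1}$. By (S4), adding general terms of high degree to a Taylor polynomial gives isolated singularities $g_N$ in $n-1$ variables with $|\alpha_1(g_N)-c|<1/N$. By Example \ref{ex} the numbers $\alpha_k(g_N+x_n^N)$ exceed $c$ and tend to $c$.

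Conversely, let $f_j$ be isolated singularities such that the $\alpha_k(f_j)$ are distinct and tend to $c$. By finite determinacy we may take $f_j\in R$. We may assume $c>0$. It suffices to show that $c\in T_{n-1}$ and that $\alpha_k(f_j)>c$ along a subsequence. Put
\[
\beta_j=\alpha_k(f_j)-n,\qquad\beta_\infty=c-n\leq0 .
\]

In $R_\m$ consider $\mathfrak{a}_j=I^{n+\beta_j}(f_j)+J_{f_j}$ and $\mathfrak{b}_j=I^{>n+\beta_j}(f_j)+J_{f_j}$. By (S2), $\mathfrak{a}_j$ has colength less than $k$ and $\mathfrak{b}_j\subsetneq\mathfrak{a}_j$. By \eqref{colength} we have $\m^k\subseteq\m\mathfrak{a}_j$. So $\mathfrak{b}_j+\m^k\neq\mathfrak{a}_j$ by Nakayama's lemma. Choose a linear form $\lambda_j$ which kills $\mathfrak{b}_j+\m^k$ but not $\mathfrak{a}_j$. It is a $k$-functional for $f_j$, and $\beta(f_j,\lambda_j)=\beta_j$.

Pass to a subsequence with a limit $\Phi$, as in \ref{const}. If $\Phi=0$, then for each $e$ we have $f_j\in\m^{e+1}$ for large $j$. Then \eqref{mult} and Theorem \ref{main}(c) give $\alpha_k(f_j)\leq(n+k)/e$, contrary to $c>0$. So $\Phi\neq0$.

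\smallskip
\textit{Claim 1:} There are positive integers $r$ and $e_0$ with the following properties.
\begin{enumerate}[\rm (i)]
\item For each $e\geq e_0$ and all large $j$, we have $h_e(f_j,\lambda_j)\in\frac1r\Z$.
\item For each large $d$ and all large $j$, there is a non-zero $g\in R$ with $g\equiv f_j$ modulo $\m^d$, such that $\beta(g,\lambda)\in\frac1r\Z$ for every $k$-functional $\lambda$ for $g$.
\end{enumerate}

Take $r$ valid in both Propositions \ref{den1} and \ref{den2}. For (i), Proposition \ref{den1} gives $d>e$ and an equation $b(\theta+e\tau)\delta=Q\delta$ for the truncation $\Phi_{<d}$. Here $Q\in V^1_eD$ and the roots of $b$ lie in $\frac1r\Z$. This equation involves finitely many elements of $K$. By Proposition \ref{special} it specializes to the truncation of $f_j$ for large $j$. Lemmas \ref{jets} and \ref{eigen} give (i).

For (ii), let $d$ exceed the order of $\Phi$. Proposition \ref{den2} gives $P\in K[x]$ with $P\equiv\Phi$ modulo $\m^d$, and an equation $q\,b(\tau)\delta=Q\delta$ in $B_P$. Here $q\in K[x]$, $q(0)\neq0$, $Q\in V^1_tD$, and the roots of $b$ lie in $\frac1r\Z$. Specialize it, after adjoining the inverses of $q(0)$ and of a non-zero coefficient of $P$. Let $g$ be the image of $P$. The argument of Lemma \ref{eigen}, on the open set where the image of $q$ is invertible, shows that $\gr^\beta_tB_g$ vanishes near the origin unless $\beta\in\frac1r\Z$. It does not vanish there for $\beta=\beta(g,\lambda)$, because $\lambda$ kills $\m^k$. This proves Claim 1.

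\smallskip
For fixed $e$ the numbers $h_e(f_j,\lambda_j)$ are bounded, by Theorem \ref{main}(c). By Claim 1(i) and a diagonal argument, we may assume that for each $e\geq e_0$ they are eventually equal to a constant $H_e\in\frac1r\Z$. Put $\Delta_e=H_e-e\beta_\infty$. For each $e\geq e_0$ and all large $j$,
\begin{equation}\label{compare}
d_e(f_j,\lambda_j)=\Delta_e-e(\beta_j-\beta_\infty).
\end{equation}

\smallskip
\textit{Claim 2:} We have $\beta_\infty\in\frac1r\Z$ and $\beta_j>\beta_\infty$ for large $j$. There are $e_1\geq e_0$ and $\Delta>0$ with $\Delta_e=\Delta$ for all $e\geq e_1$.

By \eqref{compare}, $\Delta_e$ is the limit of $d_e(f_j,\lambda_j)$. So the sequence $\Delta_e$ is non-increasing and non-negative, and the differences $\Delta_e-\Delta_{e+1}$ tend to $0$. They lie in the discrete set $\beta_\infty+\frac1r\Z$. Hence they vanish from some $e_1$ on, and $\beta_\infty\in\frac1r\Z$.

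Now \eqref{compare} and Theorem \ref{main}(b) give, for large $j$,
\[
\beta_j-\beta_\infty=d_{e_1}(f_j,\lambda_j)-d_{e_1+1}(f_j,\lambda_j)\geq0 .
\]
The $\beta_j$ are distinct, so the inequality is eventually strict. Finally Theorem \ref{main}(c) gives $\Delta\geq e_1(\beta_j-\beta_\infty)>0$. This proves Claim 2.

\smallskip
It remains to show that $c\in T_{n-1}$. Fix a large integer $e_2>\max\{e_1,\,2r(n+k)\}$. Fix $j$ so large that $0<\beta_j-\beta_\infty<1/(2r)$, that $h_e(f_j,\lambda_j)=H_e$ for $e=e_1,e_1+1$, and that Claim 1(ii) applies with $d=e_2+1$. Let $g$ be the resulting polynomial.

We have $J_g+\m^k=J_{f_j}+\m^k$, so $g$ and $f_j$ have the same $k$-functionals $\lambda$. Parts (a) and (c) of Theorem \ref{main}, with $e=e_2$, give
\begin{equation}\label{close}
|\beta(g,\lambda)-\beta(f_j,\lambda)|\leq\frac{n+k}{e_2}<\frac1{2r}
\end{equation}
for each of them.

\smallskip
\textit{Claim 3:} The origin is not isolated in $\{x\in V(g)\mid\ta_x(g)\leq c\}$.

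By \eqref{close}, the elements $\beta(g,\lambda_j)$ and $\beta_\infty$ of $\frac1r\Z$ differ by less than $1/r$. So they are equal. By Theorem \ref{main}(a) it follows that $d_e(g,\lambda_j)=\Delta$ for $e=e_1,e_1+1$. A convex non-increasing sequence with two equal consecutive terms is constant from there on. Thus $d_e(g,\lambda_j)=\Delta>0$ for all $e\geq e_1$, and Theorem \ref{main}(d) gives the claim.

\smallskip
\textit{Claim 4:} Near the origin, no other point $x\in V(g)$ has $\ta_x(g)<c$.

Let $\lambda$ be a non-zero linear form killing $I^c(g)+J_g+\m^k$. Then $\beta(g,\lambda)<\beta_\infty$, and so $\beta(g,\lambda)\leq\beta_\infty-1/r$. By \eqref{close}, $\beta(f_j,\lambda)<\beta_j$, which means that $\lambda$ kills $\mathfrak{a}_j$. Therefore $I^c(g)+J_g+\m^k$ has colength less than $k$. By \eqref{colength}, $I^c(g)+J_g$ contains $\m^{k-1}$ in $R_\m$. A point with $\ta_x(g)<c$ is singular, and by (S1) it is a zero of $I^c(g)$. This proves Claim 4.

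\smallskip
The two sets in Claims 3 and 4 are closed, by (S1). Hence there is an irreducible curve in $V(g)$ on which $\ta_x(g)=c$ at all but finitely many points. Some coordinate $x_i$ is non-constant on this curve. A general hyperplane $H=\{x_i=a\}$ then meets it in a point $x$ with $\ta_x(g)=c$. By (S3), $\ta_x(g|_H)=c$. So $c\in T_{n-1}$.
\end{proof}

\section{Denominators attached to a power series}

In this section $K$ is a field abstractly isomorphic to $\C$, and $\Phi\in K[[x]]$ is a non-zero series without constant term. Put $\widehat D=K[[x]]\langle\partial_1,\ldots,\partial_n\rangle$. A finitely generated $\widehat D$-module is \emph{holonomic} if its associated graded module, for a good filtration by order, has dimension at most $n$. This class is closed under subquotients and extensions. We use two results from \cite[Chapter 3, \S\S3--4]{Bj}.
\begin{enumerate}[\rm (B1)]
\item There is a non-zero $b_\Phi\in K[s]$ with $b_\Phi(s)\Phi^s\in\widehat D[s]\Phi^{s+1}$.
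\item If $M$ is holonomic in $n+1$ variables and $y$ is one of the variables, then $M/yM$ is holonomic in the other $n$.
\end{enumerate}

\begin{lemma}\label{hol}
The $\widehat D$-module $G=\widehat D[s]\Phi^s/\widehat D[s]\Phi^{s+1}$ is holonomic.
\end{lemma}
\begin{proof}
Let $\eta\in K$. The module $K[[x,t]][t^{-1}]t^\eta$ is holonomic. Indeed, it is generated by $t^{\eta-l}$ for a large integer $l$, and this element is killed by the $\partial_i$ and by $t\partial_t-\eta+l$. Apply (B2) in the coordinates $x$ and $y=t-\Phi$. It shows that $K[[x]][\Phi^{-1}]\Phi^\eta$ is holonomic.

Put $N_l=\widehat D[s]\Phi^{s+l}$ for $l\in\Z$. Their union is $N=K[[x]][\Phi^{-1},s]\Phi^s$, and $b_\Phi(s+l)N_l\subseteq N_{l+1}$. So $G=N_0/N_1$ is the sum of finitely many generalized eigenspaces of $s$. Localize at the prime $(s-\eta)$ of $K[s]$. As $b_\Phi(\eta+l)\neq0$ for $l\ll0$, we get $N=N_l$ for some $l$, and hence $(s-\eta)^aN\subseteq N_1$ for some $a$. Thus the $\eta$-part of $G$ is a subquotient of $N/(s-\eta)^aN$. This is an iterated extension of copies of $K[[x]][\Phi^{-1}]\Phi^\eta$.
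\end{proof}

\begin{lemma}\label{bpoint}
If $u$ lies in a holonomic $\widehat D$-module, there is a non-zero polynomial $b$ with $b(\theta)u\in V^1_x\widehat D\cdot u$.
\end{lemma}
\begin{proof}
Let $\Gamma_l$ be the image of $u$ under the operators of order at most $l$. Let $\mathfrak{M}$ be the graded maximal ideal of $\gr\widehat D$. For a constant $C$ and all $l\geq1$,
\[
\dim_K\Gamma_l/\m^{3l}\Gamma_l\leq\dim_K\gr\Gamma/\mathfrak{M}^{4l}\gr\Gamma\leq Cl^n .
\]
The module $\overline G=\bigoplus_iV^i_x\widehat Du/V_x^{i+1}\widehat Du$ is a graded module over the Weyl algebra, generated by the class $\bar u$. Let $W_l$ be the span of the $x^a\partial^{a'}$ with $|a|+|a'|\leq l$.

The operators $P\in W_l$ with $Pu\in\m^{3l}\Gamma_l$ form a subspace of codimension at most $Cl^n$. For such $P\neq0$ we have $Pu\in V_x^{2l}\widehat Du$, while the lowest weight in $P$ is at most $l$. So the lowest weight form of $P$ kills $\bar u$. These lowest forms span a subspace of $W_l$ of the same codimension. Hence $\dim W_l\bar u\leq Cl^n$, and $\overline G$ is holonomic.

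The map which is $\theta-i$ in degree $i$ is an endomorphism of $\overline G$. A holonomic module over the Weyl algebra has a finite-dimensional endomorphism ring, so this map satisfies a non-zero polynomial $b$. Then $b(\theta)\bar u=0$.
\end{proof}

Write $\Phi_{<d}$ for the sum of the terms of $\Phi$ of degree less than $d$.

\begin{proposition}\label{den1}
There are $r$ and $e_0$ with the following property. For each $e\geq e_0$ and all large $d$, the $b$-function of $\delta\in B_{\Phi_{<d}}$ for the weight $(1,\ldots,1,e)$ has its roots in $\frac1r\Z$.
\end{proposition}
\begin{proof}
Let $\Dc=\widehat D[t]\langle\partial_t\rangle$, and let $B_\Phi=\Dc\delta$ be the quotient of $\Dc$ by the left ideal generated by
\[
L_0(\Phi)=t-\Phi,\qquad L_i(\Phi)=\partial_i+(\partial_i\Phi)\partial_t\quad(1\leq i\leq n).
\]
Under the usual identification $\delta=\Phi^s$, $s=-\tau$, the quotient $V^0_t\Dc\delta/V^1_t\Dc\delta$ is the module $G$ of Lemma \ref{hol}. By (B1) and Lemmas \ref{hol} and \ref{bpoint}, Lemma \ref{two} applies. It gives finite sets $\Lambda,\Lambda'\subseteq K$ and, for every large $e$, a polynomial $\tilde b$ with roots in $e\Lambda+\Lambda'$ such that
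\[
\tilde b(\theta+e\tau)-\sum_iQ_iL_i(\Phi)\in V^1_e\Dc
\]
for some $Q_i\in\Dc$. This remains true when $\Phi$ and the coefficients of the $Q_i$ are truncated in high degree.

So for large $d$ the $b$-function in the statement divides $\tilde b$. Its roots are rational by \ref{deform}. Choose a $\Q$-linear retraction $\rho\colon K\to\Q$. The roots then lie in $e\rho(\Lambda)+\rho(\Lambda')$. Take for $r$ a common denominator of the elements of $\rho(\Lambda)\cup\rho(\Lambda')$.
\end{proof}

The second bound uses the excellence of $K[[x]]$, through resolution of singularities.

\begin{proposition}\label{den2}
There is $r$ with the following property. For each large $d$ there is a non-zero $P\in K[x]$, congruent to $\Phi$ modulo $\m^d$, whose local Bernstein--Sato polynomial at the origin has its roots in $\frac1r\Z$.
\end{proposition}
\begin{proof}
Put $\widehat A=K[[x]]$ and let $A\subseteq\widehat A$ be the henselization of $K[x]_\m$. By resolution for excellent schemes of characteristic zero \cite{Te}, there is a regular closed subscheme $Y\subseteq\PP^m_{\widehat A}$, birational over $\Spec\widehat A$ and isomorphic to it over $\{\Phi\neq0\}$, on which the divisor of $\Phi$ has simple normal crossing support. Let $r$ be the product of the multiplicities of this divisor. Let $d\geq2$ exceed the order of $\Phi$.

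\smallskip
\textit{Step 1: an algebraic approximation.} Cover $Y$ by finitely many affine open subsets $W$ of $\PP^m_{\widehat A}$ with the following properties. The ideal of $Y$ in $W$ has $m$ generators $\varphi_i$. On $Y\cap W$, the function $\Phi$ is a unit times $\prod y_l^{a_l}$, where the $y_l\in\Oc(W)$ define the components of the divisor. At each closed point of $Y\cap W$ over the origin, the $\varphi_i$ and those $y_l$ which vanish there are part of a regular system of parameters of $W$.

The element $\Phi$, the subscheme $Y$, the cover, the equations and the isomorphism over $\{\Phi\neq0\}$ all descend to a finitely generated $A$-subalgebra $A_1$ of $\widehat A$. By Artin approximation \cite[Theorem 1.10]{A}, there is an $A$-algebra map $A_1\to A$ congruent to the inclusion modulo $\m^d$. Base change along it gives $\Phi'\in A$ and $Y'\subseteq\PP^m_A$.

The closed points of $Y'$ lie over the origin, and there the new equations agree with the old ones modulo $\m^2$. So the condition on regular parameters still holds. Hence $Y'$ is regular and $\Phi'$ is locally a unit times a monomial in regular parameters, with the same exponents $a_l$. In particular $\{\Phi'\neq0\}$ is dense in $Y'$, so $Y'$ is a log resolution of $\Phi'$.

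It spreads out over an affine \'etale neighbourhood $(X',o)$ of the origin. By Kashiwara's theorem \cite{Ka}, each root of the Bernstein--Sato polynomial of $\Phi'$ at $o$ lies in $\frac1{a_l}\Z$ for one of the multiplicities $a_l$. Thus all roots lie in $\frac1r\Z$.

\smallskip
\textit{Step 2: a polynomial approximation.} Embed $X'$ in an affine space with $o$ at the origin and the $x_i$ among the coordinates. Let $Z\subseteq X'$ be the subscheme defined by $\Phi'$; it has dimension $n-1$. Define $\psi\colon X'\to\A^n$ by $\psi_i=x_i+q_i$, where the $q_i$ are general forms of degree $d$.

The $q_i$ have no common zero on the closure of $Z$ at infinity, so $\psi|_Z$ is finite. A dimension count gives $\psi^{-1}(0)\cap Z=\{o\}$. Also $\psi$ is \'etale at $o$. Therefore the completed local ring at $0$ of the scheme-theoretic image of $Z$ maps isomorphically onto $\widehat\Oc_{Z,o}$. So the ideal of this image contains a polynomial $P$ such that $\psi^*P$ is a unit times $\Phi'$ at $o$.

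On $K[[x]]$ the map $\psi^*$ is the identity modulo $\m^d$. After multiplying $P$ by a polynomial which does not vanish at $0$, we get $P\equiv\Phi'\equiv\Phi$ modulo $\m^d$. The local Bernstein--Sato polynomial is unchanged by \'etale maps and by units, so $P$ is as required.
\end{proof}

\section{Proofs of Corollaries \ref{cor-T}, \ref{cor-fin} and \ref{cor-gap}}

\begin{proof}[Proof of Corollary \ref{cor-T}]
We have $S_{n,1}\subseteq T_n$, and by (S4) the set $T_n$ lies in the closure of $S_{n,1}$. So the two sets have the same limit points, and the same limit points from below. Theorem \ref{main-T} gives the second assertion. Adding a variable which does not occur shows that $T_{n-1}\subseteq T_n$. Hence $T_n\cup\{0\}$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fin}]
An infinite intersection would have a limit point in the interval. By Theorem \ref{main-T} that point would lie in $T_{n-1}$.
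\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-gap}]
The spectral numbers below $c$ of such a singularity lie in $S_{n,1}\cup\cdots\cup S_{n,k}$. By Theorem \ref{main-T}, $c$ is not a limit from below of this set. For the last assertion, recall that the geometric genus is the number of spectral numbers which are at most $1$.
\end{proof}

\end{document}
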